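# Uniform Equilibria in Zero-Sum Team Stochastic Games

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that every finite stochastic game played by two teams with opposite payoffs has a uniform equilibrium. The teams may have any size, their members randomize independently, and the transitions are arbitrary. Existence of uniform equilibria with three or more players is a long-standing open problem. For two teams it was previously established for absorbing games, which have a single non-absorbing state.

The proof has two parts. First, we differentiate the equilibrium payoff in the discount rate, a step that resembles the differentiation in the opponent's policy in Kalogiannis et al. (2025). This gives an envelope identity, which shows that continuation payoffs have vanishing drift under patient discounted equilibria. Second, we show that in any $n$-player game, discounted equilibria with polynomially vanishing drift can be assembled into a uniform equilibrium. Against a single adversary, the resulting equilibrium can be chosen to attain the team-maxmin value.

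## 1 Introduction

In a stochastic game (Shapley, 1953), the players' actions determine both their current payoffs and the law of the next state. If payoffs are discounted, stationary equilibria always exist (Fink, 1964), but they depend on the discount rate. A *uniform equilibrium* asks for more: for each accuracy, one strategy profile must be an approximate equilibrium of every sufficiently long game.

Uniform equilibria exist in two-player zero-sum games (Mertens and Neyman, 1981) and in all two-player games (Vieille, 2000). With more players, the existence results that we know of restrict the transitions or add a correlation device.

We leave the transitions unrestricted and consider two teams. Members of a team share a payoff, and the two teams' payoffs are opposite. Teammates randomize independently, and any one of them may deviate. This is the dynamic version of the model of von Stengel and Koller (1997), and its discounted form is studied in multi-agent reinforcement learning (Kalogiannis et al., 2023, 2024). Solan (2000) proved existence for *absorbing* games with two teams. For general state spaces we know of no answer to the following question, even when two players face one:

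> *Does every zero-sum team stochastic game have a uniform equilibrium?* (★)

We show that it does. Three obstacles stand in the way.

First, a team cannot be merged into one player. Suppose two teammates earn 1 when they choose the same bit and an adversary chooses the other bit. A merged team secures $1/2$, whereas independent teammates get at most $1/4$ against a best response.

Second, the Mertens–Neyman strategies of the two sides do not fit together. Each side plays a discounted optimal strategy and adjusts its own discount rate to the payoffs it has seen. In a team game, a discounted equilibrium strategy protects only against unilateral deviations from the profile with the *same* rate.

Third, passing to the limit is unsound in general. Sorin (1986) gave a two-player game whose discounted equilibrium payoffs stay away from all uniform equilibrium payoffs.

### 1.1 Technical Overview

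A related argument is that of Kalogiannis et al. (2025) for discounted two-player games. A player's payoff is nonconcave in her policy but concave in her occupancy measure. Adding a strongly concave function of that measure makes her best response unique and regular. The opponent's policy moves her set of occupancy measures but leaves her set of policies fixed. Her optimal value can therefore be differentiated with the best response held constant. The first step below uses their regularizer to rederive known results, and the second resembles their differentiation step.

- At a fixed discount rate $\lambda$, the regularizer produces stationary equilibria. Against one adversary, it produces an equilibrium that is optimal for the team.
- The rate $\lambda$ also moves the occupancy measures and leaves the policy sets fixed. We differentiate the equilibrium payoff $v_\lambda$ in $\lambda$. The regularizer gives no control that is uniform as $\lambda\to0$, so this step takes its regularity from semialgebraicity.
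- In a zero-sum team game, whenever one player is indifferent between two actions, so is everybody else. The motion of the policies thus drops out of the derivative. What remains is the *drift*, the expected change of the continuation payoff over the effective horizon $1/\lambda$.
- The drift equals $(1-\lambda)\lambda\,dv_\lambda/d\lambda$. It tends to zero because $v_\lambda$ is bounded and semialgebraic.
- With small drift, average stage payoffs track continuation payoffs, and the players can test this. A deviator can raise her continuation payoff only by giving up stage payoffs, which makes the test fail. She is then identified and punished.

### 1.2 Our Contributions

The answer to (★) is the following.

**Theorem.** *In every finite zero-sum team stochastic game, every accumulation point of stationary discounted equilibrium payoffs, as the discount rate tends to zero, is a uniform equilibrium payoff. In particular, a uniform equilibrium exists.*

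We also obtain three further results.

- Theorem 3.1 is a sufficient condition for uniform equilibrium in arbitrary $n$-player games.
- Theorem 4.4 extends the theorem of von Stengel and Koller to undiscounted games with one adversary.
- Corollary 4.5 extends the constant payoff theorem of Oliu-Barton and Ziliotto (2021) from two players to two teams.

**Key ingredients.** The new steps are the envelope identity for team equilibria and the conversion of small drift into a uniform equilibrium. We combine them with the semialgebraic method of Bewley and Kohlberg (1976), the punishments of Neyman (2003), and the blame rule of Alon et al. (2024). We do not settle the existence problem for general $n$-player games.

## 2 Preliminaries

**Notation.** We write $[n]=\{1,\dots,n\}$, and $\Delta(Z)$ for the distributions on a finite set $Z$. The norm $\|\cdot\|$ is the maximum over all coordinates, and $\|\cdot\|_2$ is the Euclidean norm. We write $a\wedge b=\min\{a,b\}$.

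### 2.1 Team Stochastic Games

**Definition 1.** A *stochastic game* consists of:

- players $i\in[n]$ and a finite state space $S$;
- finite action sets $A_i$, with $A=\prod_iA_i$;
- transitions $p:S\times A\to\Delta(S)$;
- payoffs $u_i:S\times A\to[-1,1]$.

It is a *zero-sum team game* if $u_i=\eta_iu$ for one function $u$ and signs $\eta_i\in\{\pm1\}$. It is an *adversarial team game* if, in addition, $\eta_n=-1$ and all other signs are $+1$.

At stage $t=0,1,\dots$, all players observe the history $(s_0,a_0,\dots,s_t)$ and choose actions independently. Let $\mathcal F_t$ be the $\sigma$-field of this history. For a profile $\sigma$ of behavior strategies, put
$$\gamma^i_T(s,\sigma)=\frac1T\,\mathbb E_{s,\sigma}\sum_{t<T}u_i(s_t,a_t).$$

**Definition 2.** A vector $w=(w_i(s))_{i,s}$ is a *uniform equilibrium payoff* if for every $\varepsilon>0$ there are a profile $\sigma$ and a horizon $T_0$ such that
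$$\gamma_T^i(s,\sigma)\ge w_i(s)-\varepsilon,\qquad \gamma^i_T(s,\tau_i,\sigma_{-i})\le w_i(s)+\varepsilon$$
for all $T\ge T_0$, all $i$ and $s$, and all strategies $\tau_i$.

The $\lambda$-discounted payoff $\mathbb E\sum_t\lambda(1-\lambda)^tu_i(s_t,a_t)$ is the average of the $\gamma^i_T$ with weights $\lambda^2T(1-\lambda)^{T-1}$. So the same inequalities hold, with $2\varepsilon$ in place of $\varepsilon$, for all small $\lambda$.

### 2.2 Discounted Equilibria and Occupancy Measures

Fix $\lambda\in(0,1)$ and a stationary profile $x\in\prod_i\Delta(A_i)^S$. Let $P$ be its transition matrix, and let $g_j\in\mathbb R^S$ be player $j$'s expected stage payoff. The matrix
$$R=\lambda\big(\mathrm{Id}-(1-\lambda)P\big)^{-1}$$
is stochastic, and its rows are the state occupancy measures. The discounted payoff is $v_j=Rg_j$. It solves
$$v_j=\lambda g_j+(1-\lambda)Pv_j. \tag{1}$$

Let $Q_j(s,a_i)$ be the expectation of $\lambda u_j(s,a)+(1-\lambda)v_j(s')$ when player $i$ plays $a_i$ at $s$ and the others follow $x$.

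**Definition 3.** The profile $x$ is a *$\lambda$-equilibrium* if
$$Q_i(s,a_i)\le v_i(s)\qquad\text{for all } i,\ s,\ a_i. \tag{2}$$
The *drift* of a profile $x$ is $e=(e_j)_j$, where $e_j=v_j-Rv_j=R(g_j-v_j)$.

Condition (2) is the usual characterization of a stationary equilibrium from every initial state. By (1), it holds with equality whenever $x_i(a_i|s)>0$.

**Lemma 2.1 (Sensitivity).** *Along a differentiable curve of pairs $(\lambda,x)$,*
$$\lambda\dot v_j=\frac{\dot\lambda}{1-\lambda}\,e_j+Rb_j,\qquad b_j(s)=\sum_i\sum_{a_i}\dot x_i(a_i|s)\,Q_j(s,a_i).$$

*Proof.* Differentiating (1) gives $(\mathrm{Id}-(1-\lambda)P)\dot v_j=\dot\lambda(g_j-Pv_j)+b_j$. Equation (1) also gives $g_j-Pv_j=(g_j-v_j)/(1-\lambda)$. Multiply by $R$. ∎

For a uniformly distributed initial state, put
$$\Gamma_j(x)=\frac1{|S|}\sum_sv_j(s),\qquad d(s')=\frac1{|S|}\sum_sR(s,s')\ge\frac{\lambda}{|S|}.$$
The *occupancy measure* of player $i$ is $q_i(x)(s,a_i)=d(s)\,x_i(a_i|s)$.

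**Lemma 2.2 (Hidden linearity).** *Fix $\lambda$.*

1. *For fixed $x_{-i}$, the map $x_i\mapsto q_i(x)$ is a bijection onto a convex polytope, and $\Gamma_i$ is linear in $q_i$.*
2. *If $\langle\nabla_{x_i}\Gamma_i(x),x_i'-x_i\rangle\le0$ for all $i$ and $x_i'$, then $x$ is a $\lambda$-equilibrium.*

*Proof.* Part 1 is the linear programming description of the decision process that player $i$ faces (Puterman, 1994, §6.9). For part 2, let $x_i'$ play $a_i$ at $s$ and agree with $x_i$ elsewhere. By Lemma 2.1, the inner product equals $d(s)\big(Q_i(s,a_i)-v_i(s)\big)/\lambda$. ∎

### 2.3 Two Classical Tools

Sets defined from polynomial inequalities by first-order formulas are semialgebraic. In particular, $v$ and $e$ are semialgebraic functions of $(\lambda,x)$, and the set of pairs satisfying (2) is semialgebraic.

**Fact 2.3** (Bochnak et al., 1998; van den Dries, 1998).

1. A semialgebraic subset of $(0,1)\times\mathbb R^D$ with a nonempty fiber over each $\lambda$ contains the graph of a semialgebraic map.
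2. A semialgebraic function $\varphi:(0,1)\to\mathbb R$ is $C^1$ on some interval $(0,\lambda_0)$, and its derivative there is semialgebraic. It has a limit in $[-\infty,\infty]$ as $\lambda\to0$. If this limit is $0$, then $|\varphi(\lambda)|\le C\lambda^\alpha$ near $0$, for some $C$ and some $\alpha\in(0,1]$.

The *discounted minmax value* $m_{i,\lambda}\in\mathbb R^S$ is the fixed point of the monotone contraction
$$(\mathcal M_ih)(s)=\min_{y\in\prod_{j\ne i}\Delta(A_j)}\ \max_{a_i}\ \mathbb E_{y}\big[\lambda u_i(s,a)+(1-\lambda)h(s')\big].$$

**Fact 2.4** (Neyman, 2003, extending Mertens and Neyman, 1981). The limit $m_i=\lim_{\lambda\to0}m_{i,\lambda}$ exists. For every $\varepsilon>0$ there are a profile $\varrho^i$ of the players other than $i$ and a horizon $T_1$ such that
$$\gamma^i_T(s,\tau_i,\varrho^i)\le m_i(s)+\varepsilon\qquad\text{for all } s,\ \tau_i\text{ and }T\ge T_1.$$

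At a $\lambda$-equilibrium, (2) gives $\mathcal M_iv_i\le v_i$. Iterating $\mathcal M_i$ yields
$$m_{i,\lambda}\le v_i. \tag{3}$$

## 3 From Small Drift to Uniform Equilibrium

The result of this section holds for every stochastic game and does not use the team structure.

**Theorem 3.1 (Drift criterion).** *Suppose that for every $\lambda\in(0,\lambda_0)$ there is a $\lambda$-equilibrium $x_\lambda$ whose payoff $v_\lambda$ and drift $e_\lambda$ satisfy*
$$\|v_\lambda-w\|+\|e_\lambda\|\le C\lambda^\alpha, \tag{4}$$
*where $\alpha\in(0,1]$. Then $w$ is a uniform equilibrium payoff.*

Fix an integer $\nu\ge7/\alpha$, and an integer $K\ge2$ with $K^{-\nu}<\lambda_0$. Divide time into consecutive blocks indexed by $k=K,K+1,\dots$. Block $k$ has length $L_k=k^{\nu-1}$ and uses the rate $\lambda_k=k^{-\nu}$. Write $x^k,v^k,e^k$ for $x_{\lambda_k},v_{\lambda_k},e_{\lambda_k}$. Then
$$\lambda_kL_k=1/k,\qquad \|v^k-w\|+\|e^k\|\le Ck^{-7}. \tag{5}$$

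> **Strategy 1: Play, test, blame.** Fix $\varepsilon>0$. For $k=K,K+1,\dots$:
>
> 1. Play $x^k$ throughout block $k$.
> 2. For each player $i$, compute
> $$D^k_i=\frac1{L_k}\sum_{t\in\text{block }k}\big(u_i(s_t,a_t)-v^k_i(s_t)\big).$$
> 3. If $|D_i^k|\le1/k$ for all $i$, the block *passes*, and block $k+1$ begins.
> 4. Otherwise the block *fails*. Apply the rule of Lemma 3.3 to the play in this block, to name a player $f$. From then on, the other players follow $\varrho^f$ from Fact 2.4, started afresh, and $f$ plays a fixed action.

Three lemmas drive the analysis. The first says that obedient players rarely fail the test.

**Lemma 3.2 (False alarms).** *If all players follow $x^k$ in block $k$, then from every starting state the block fails with probability at most $\delta_k=n(4+12C)k^{-4}$.*

The second says that a failure can be attributed to the right player. It is due to Alon et al. (2024). We include a proof, with a weaker constant, for games with states.

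**Lemma 3.3 (Blame).** *Fix an initial state, a length $L$ and a profile $x$. Let $\mathcal B$ be a set of $L$-stage plays whose probability under $x$ is at most $\delta$. There is a map $f:\mathcal B\to[n]$ such that, for every $i$ and $\tau_i$,*
$$\mathbb P_{\tau_i,x_{-i}}\big(\omega\in\mathcal B,\ f(\omega)\ne i\big)\le2n^2\sqrt\delta.$$

The third says that nobody can raise her continuation payoff before punishment starts. Let $\sigma$ be the profile of Strategy 1. Let $\theta$ be the first stage after the failed block, with $\theta=\infty$ if no block fails.

**Lemma 3.4 (Continuation payoffs).** *For all $i$, $\tau_i$, $s$ and $t$,*
$$\mathbb E_{s,\tau_i,\sigma_{-i}}\,w_i(s_{t\wedge\theta})\le w_i(s)+\frac{8+6C}K,\qquad \mathbb E_{s,\sigma}\,w_i(s_{t\wedge\theta})\ge w_i(s)-\frac{8+6C}K.$$

Appendix B proves these lemmas and Theorem 3.1.

## 4 Main Results – Zero-Sum Team Games

In a zero-sum team game, $v,e,g,Q,\Gamma$ without a player index refer to the payoff $u$. The quantities of player $i$ are $\eta_i$ times these. In an adversarial team game, the *team-maxmin values* are
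$$v^*_\lambda=-m_{n,\lambda},\qquad v^*=-m_n.$$
By Fact 2.4, the team can guarantee $v^*-\varepsilon$ in all long games.

### 4.1 Regularized Best Responses

**Proposition 4.1.** *Fix $\lambda\in(0,1)$. Every stochastic game has a $\lambda$-equilibrium. An adversarial team game has one with $v=v_\lambda^*$.*

The first statement is Fink's theorem. The second is the discounted form of the theorem of von Stengel and Koller; see also Kalogiannis et al. (2023). Appendix C derives both from the occupancy regularizer.

### 4.2 Differentiating in the Discount Rate

**Theorem 4.2 (Envelope identity).** *In a zero-sum team game, let $\lambda\mapsto x_\lambda$ be a semialgebraic selection of $\lambda$-equilibria. Then, for all small $\lambda$,*
$$e_\lambda=(1-\lambda)\,\lambda\,\frac{dv_\lambda}{d\lambda}. \tag{6}$$
*Moreover, $e_\lambda\to0$ as $\lambda\to0$.*

*Proof.* By Fact 2.3, the selection is $C^1$ on some interval $(0,\lambda_0)$. Fix $\lambda$ in this interval, a player $i$ and a state $s$. Each action $a_i$ falls under one of two cases.

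- If $x_i(a_i|s)=0$, then $\dot x_i(a_i|s)=0$, because a nonnegative function is at an interior minimum.
- If $x_i(a_i|s)>0$, then (2) is tight, so $\eta_iQ(s,a_i)=\eta_iv(s)$. Hence $Q(s,a_i)=v(s)$, whichever team $i$ belongs to.

It follows that
$$\sum_{a_i}\dot x_i(a_i|s)\,Q(s,a_i)=v(s)\sum_{a_i}\dot x_i(a_i|s)=0.$$
Thus $b=0$ in Lemma 2.1, which proves (6).

For each $s$, the function $\lambda\,dv_\lambda(s)/d\lambda$ is semialgebraic, so it has a limit as $\lambda\to0$. Suppose this limit is nonzero. Then near $0$ the derivative has constant sign and magnitude at least $c/\lambda$, for some $c>0$. Integrating contradicts $|v_\lambda(s)|\le1$. ∎

### 4.3 Existence and Optimality

**Theorem 4.3 (Existence).** *In a zero-sum team game, let $w\in\mathbb R^S$ be the limit of the payoffs $v$ of a sequence of $\lambda$-equilibria with $\lambda\to0$. Then $(\eta_iw)_i$ is a uniform equilibrium payoff. At least one such $w$ exists.*

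*Proof.* Such a $w$ exists by Proposition 4.1 and compactness.

For each $\lambda$, the set of $\lambda$-equilibria is nonempty and compact. By Fact 2.3, there is a semialgebraic selection $x_\lambda$ that minimizes $\|v-w\|$ over this set. The function $\|v_\lambda-w\|$ has a limit as $\lambda\to0$. It tends to $0$ along the given sequence of rates, so the limit is $0$.

Theorem 4.2 gives $\|e_\lambda\|\to0$. Applying Fact 2.3 to $\|v_\lambda-w\|+\|e_\lambda\|$ yields (4) for all players. Theorem 3.1 concludes the proof. ∎

**Theorem 4.4 (Uniform team-maxmin equilibrium).** *In an adversarial team game, $(\eta_iv^*)_i$ is a uniform equilibrium payoff. No uniform equilibrium payoff gives the team more than $v^*(s)$ at any state $s$.*

*Proof.* The first claim follows from Proposition 4.1, Fact 2.4 and Theorem 4.3.

For the second, let $w$ be the team's part of a uniform equilibrium payoff, and let $\sigma$ witness it with accuracy $\varepsilon$. After each history, let the adversary minimize the expectation of $\lambda u+(1-\lambda)v_\lambda^*(s')$ against the team's current mixed actions. These form a product distribution, so this reply holds the team's discounted payoff to at most $v^*_\lambda$.

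By the remark after Definition 2, $-v^*_\lambda\le-w+2\varepsilon$ for all small $\lambda$. Let $\lambda\to0$ and then $\varepsilon\to0$. ∎

The envelope identity also describes how payoffs accumulate over time.

**Corollary 4.5 (Constant payoff).** *In a zero-sum team game, uniformly over all $\lambda$-equilibria and all $l\ge0$,*
$$\Big\|\sum_{t<l}\lambda(1-\lambda)^tP^tg-\big(1-(1-\lambda)^l\big)v\Big\|\longrightarrow0\qquad\text{as }\lambda\to0.$$

The proof is in Appendix C.

## 5 Conclusion and Future Work

Question (★) has a positive answer for all team sizes and all transitions. Until a test fails, the equilibrium simply plays discounted equilibria with slowly decreasing rates.

The payoff structure enters only in Theorem 4.2. Sorin's example shows that the conclusion about limits of discounted payoffs fails without it. Existence for two teams with unrelated payoffs and general state spaces would therefore need a different argument. Our equilibria rely on threats, and we do not claim that they are subgame perfect. We also give no explicit bound on the horizon $T_0$.

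# Appendix

## Roadmap of the Appendix

- Appendix A compares the results with earlier work.
- Appendix B proves the drift criterion.
- Appendix C contains the remaining proofs for Section 4.

## A Further Related Work

### A.1 Undiscounted Stochastic Games

Existence results for more than two players include three-player absorbing games (Solan, 1999) and certain quitting games (Solan and Vieille, 2001). Others cover additive transitions (Flesch et al., 2007) and product state spaces (Flesch et al., 2008). Solan and Vieille (2002) prove existence in general when a correlation device is available.

The closest result is that of Solan (2000). It allows the two teams to have unrelated payoffs but requires an absorbing game. Theorem 4.3 requires opposite payoffs and allows any state space. Combining discounted equilibria with statistical tests and threats goes back at least to Vrieze and Thuijsman (1989).

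### A.2 The Constant Payoff Property

Sorin, Venel and Vigeral (2010) conjectured the constant payoff property for two-player zero-sum games, and Oliu-Barton and Ziliotto (2021) proved it. The two-player cases of vanishing drift and of Corollary 4.5 should be credited to that work. The proof of Theorem 4.2 uses indifference conditions and no minimax equality, which is why it applies to teams.

### A.3 Team Games and Hidden Concavity

Von Stengel and Koller (1997) showed that a team-maxmin strategy in a one-shot game extends to a Nash equilibrium. Kalogiannis et al. (2023) compute equilibria of discounted adversarial team games, and Anagnostides et al. (2026) study the complexity of team zero-sum games.

The quadratic occupancy regularizer was applied to teams by Kalogiannis et al. (2024). Kalogiannis et al. (2025) showed that it makes best responses Lipschitz, by working in the uncoupled policy spaces. The guarantees in these papers degrade as the discount rate vanishes, and they do not address undiscounted payoffs.

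## B Proof of the Drift Criterion

### B.1 False Alarms

*Proof of Lemma 3.2.* Fix a player, and drop the player and block indices. Since $e=R(g-v)$,
$$g-v=\frac1\lambda\big(\mathrm{Id}-(1-\lambda)P\big)e=\frac1\lambda(\mathrm{Id}-P)e+Pe.$$
Applying $P^j$ and summing gives, for every $l\ge0$,
$$\Big\|\sum_{j<l}P^j(g-v)\Big\|\le\Big(\frac2\lambda+l\Big)\|e\|. \tag{7}$$

Number the stages of the block $0,\dots,L-1$, and put $z_t=u(s_t,a_t)-v(s_t)$. Then $|z_t|\le2$, and $z_t$ is $\mathcal F_{t+1}$-measurable. Since $L\le1/\lambda$, the Markov property and (7) give
$$\Big|\mathbb E\Big[\sum_{t<r<L}z_r\,\Big|\,\mathcal F_{t+1}\Big]\Big|\le\frac{3\|e\|}\lambda.$$
Therefore
$$\mathbb E\Big(\sum_{t<L}z_t\Big)^2=\sum_{t<L}\mathbb Ez_t^2+2\sum_{t<L}\mathbb E\Big[z_t\sum_{t<r<L}z_r\Big]\le4L+\frac{12L\|e\|}\lambda.$$
Divide by $L^2$, and use (5) and $\nu\ge7$. This gives $\mathbb E(D^k_i)^2\le(4+12C)k^{-6}$. Chebyshev's inequality at level $1/k$ and a union bound over players finish the proof. ∎

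### B.2 Identifying the Deviator

*Proof of Lemma 3.3, following Alon et al. (2024).* First fix one strategy $\tau_i$ for each player. Let $\pi_0$ be the law of the play under $x$. Let $\pi_i$ be its law when only $i$ switches to $\tau_i$, and $\pi_{ij}$ its law when both $i$ and $j$ switch.

The probability of a play is a product of one factor for the transitions and one factor for each player. Hence $\pi_i(\omega)\pi_j(\omega)=\pi_0(\omega)\pi_{ij}(\omega)$ for $i\ne j$. By the Cauchy–Schwarz inequality,
$$\sum_{\omega\in\mathcal B}\pi_i(\omega)\wedge\pi_j(\omega)\le\sum_{\omega\in\mathcal B}\sqrt{\pi_0(\omega)\pi_{ij}(\omega)}\le\sqrt\delta. \tag{8}$$

For a randomized rule $\phi:\mathcal B\to\Delta([n])$, define
$$\mathrm{Err}(\phi;\pi_1,\dots,\pi_n)=\sum_i\sum_{\omega\in\mathcal B}\pi_i(\omega)\big(1-\phi_i(\omega)\big).$$
By (8), the rule that blames a player $j$ with the largest $\pi_j(\omega)$ has $\mathrm{Err}\le n^2\sqrt\delta$.

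This rule depends on the deviations, and we now remove that dependence. By Kuhn's theorem, the laws $\pi_i$ that player $i$ can induce form a compact convex set. The function $\mathrm{Err}$ is affine in $\phi$ and linear in $(\pi_1,\dots,\pi_n)$. The minimax theorem therefore gives one rule $\phi$ with $\mathrm{Err}\le n^2\sqrt\delta$ for all deviations.

Let $f(\omega)$ be a player with the largest $\phi_j(\omega)$. If $f(\omega)\ne i$, then $1-\phi_i(\omega)\ge1/2$. All terms of $\mathrm{Err}$ are nonnegative, so the bound follows. ∎

### B.3 Continuation Payoffs

Let $k(t)$ be the index of the block containing stage $t$. We use the following observation twice.

> **(P)** For every $t$, the stages before $t\wedge\theta$ consist of complete blocks that passed, followed by at most one further stretch. This stretch lies in a single block, which either failed or is unfinished.

We also use $\sum_{k\ge K}k^{-2}\le2/K$.

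*Proof of Lemma 3.4.* Fix $i$, and put
$$z_t=u_i(s_t,a_t)-v_i^{k(t)}(s_t),\qquad c_k=\frac{\lambda_k}{1-\lambda_k}\le2\lambda_k.$$
On the event $\{t<\theta\}\in\mathcal F_t$, the players other than $i$ follow $x^k$ with $k=k(t)$. Whatever player $i$ does, (2) gives
$$\mathbb E\big[\lambda_ku_i(s_t,a_t)+(1-\lambda_k)v_i^k(s_{t+1})\,\big|\,\mathcal F_t\big]\le v^k_i(s_t).$$
Equivalently,
$$\mathbb E\big[v_i^k(s_{t+1})+c_kz_t\,\big|\,\mathcal F_t\big]\le v^k_i(s_t). \tag{9}$$
Equality holds if $i$ also follows $x^k$. Define
$$X^\pm_t=v^{k(t)}_i(s_t)+\sum_{r<t}c_{k(r)}z_r\ \pm\sum_{k=K}^{k(t)-1}\|v^{k+1}-v^k\|.$$
The last sum absorbs the change from $v^k$ to $v^{k+1}$ between blocks. By (9), $X^-_{t\wedge\theta}$ is a supermartingale under $(\tau_i,\sigma_{-i})$, and $X^+_{t\wedge\theta}$ is a submartingale under $\sigma$.

We bound the three terms of $X^\pm_{t\wedge\theta}$ on every play.

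- The first term is within $C/K$ of $w_i(s_{t\wedge\theta})$, by (5).
- In the second, a block that passed contributes $|c_kL_kD_i^k|\le2/k^2$. The remaining stretch in (P) contributes at most $2c_kL_k\le4/K$. The total is at most $8/K$ in absolute value.
- The third is at most $\sum_{k\ge K}2Ck^{-7}\le4C/K$ in absolute value.

Thus $|X^\pm_{t\wedge\theta}-w_i(s_{t\wedge\theta})|\le(8+5C)/K$. Also $|X_0^\pm-w_i(s_0)|\le C/K$. Taking expectations proves both inequalities. ∎

### B.4 Completing the Proof

*Proof of Theorem 3.1.* Fix $\varepsilon>0$, and let $T_1$ work in Fact 2.4 for all players. By (3) and (4), $m_i\le w_i$. Also $\|w\|\le1$. Below, the constants in $O(1/K)$ depend only on $n$ and $C$.

**Before punishment.** Fix a horizon $T$ and a player $i$. In a block that passed, the average of $u_i(s_t,a_t)-w_i(s_t)$ is at most $1/k+Ck^{-7}$ in absolute value. By (P), on every play,
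$$\Big|\sum_{t<T\wedge\theta}\big(u_i(s_t,a_t)-w_i(s_t)\big)\Big|\le\frac{(1+C)T}K+2L_{k(T)}. \tag{10}$$
Block $k$ has length $k^{\nu-1}$, and it starts at a stage of order $k^\nu$ as $k\to\infty$. So, for fixed $K$, we have $L_{k(T)}/T\to0$ as $T\to\infty$.

**Unilateral deviations.** Suppose player $i$ uses $\tau_i$. Condition on a history at the start of block $k$ in which no block has failed. Her continuation is a behavior strategy for that block, and the other players follow $x^k$ throughout it. Lemmas 3.2 and 3.3, summed over blocks, give
$$\mathbb P(\theta<\infty,\ f\ne i)\le\sum_{k\ge K}2n^2\sqrt{\delta_k}=O(1/K). \tag{11}$$

On the event $\{\theta\le T,\ f=i\}$, Fact 2.4 and $m_i\le w_i$ give
$$\mathbb E\Big[\sum_{\theta\le t<T}u_i(s_t,a_t)\,\Big|\,\mathcal F_\theta\Big]\le(T-\theta)\big(w_i(s_\theta)+\varepsilon\big)+2T_1.$$
The term $2T_1$ covers the case $T-\theta<T_1$. On the event $\{\theta\le T,\ f\ne i\}$, the same sum is at most $(T-\theta)(w_i(s_\theta)+2)$.

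Combining these bounds with (10) and (11) gives
$$\gamma_T^i(s,\tau_i,\sigma_{-i})\le\frac1T\sum_{t<T}\mathbb E\,w_i(s_{t\wedge\theta})+\varepsilon+O(1/K)+\frac{2L_{k(T)}+2T_1}T.$$
By Lemma 3.4, the first term on the right is at most $w_i(s)+O(1/K)$.

**Obedient play.** Under $\sigma$, Lemma 3.2 gives $\mathbb P(\theta<\infty)\le\sum_{k\ge K}\delta_k=O(1/K)$. From stage $\theta$ on, each stage payoff is at least $w_i(s_\theta)-2$. By (10) and Lemma 3.4,
$$\gamma^i_T(s,\sigma)\ge w_i(s)-O(1/K)-\frac{2L_{k(T)}}T.$$

**Choice of parameters.** Choose $K$ so large that the $O(1/K)$ terms in each of the two bounds total at most $\varepsilon$. Then choose $T_0$ so that $2L_{k(T)}+2T_1\le\varepsilon T$ for all $T\ge T_0$. Neither choice depends on $i$, $s$ or $\tau_i$. Definition 2 holds with accuracy $3\varepsilon$. ∎

## C Zero-Sum Team Games

### C.1 Regularized Best Responses

*Proof of Proposition 4.1.* For $\mu>0$, put
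$$\Gamma_i^\mu(x)=\Gamma_i(x)-\frac\mu2\|q_i(x)\|_2^2.$$
This function is smooth, and it is within $\mu/2$ of $\Gamma_i$. For fixed $x_{-i}$, Lemma 2.2 shows that it is a strongly concave function of $q_i$ on a convex set. It therefore has a unique maximizer $x_i$. Player $i$'s policy set is compact and does not depend on $x_{-i}$, so this maximizer is continuous in $x_{-i}$.

**General games.** By Brouwer's theorem, the regularized best-response map has a fixed point. At any accumulation point of these fixed points as $\mu\to0$, each $x_i$ maximizes $\Gamma_i(\cdot,x_{-i})$. By Lemma 2.2, that point is a $\lambda$-equilibrium.

**One adversary.** Write $x$ for the team's profile and $y$ for the adversary's policy. Define
$$\Phi^\mu(x)=\min_y\Big[\Gamma(x,y)+\frac\mu2\|q_n(x,y)\|_2^2\Big].$$
Let $x^\mu$ maximize $\Phi^\mu$, and let $y^\mu$ be the unique minimizer at $x^\mu$. By Danskin's theorem, the directional derivatives of $\Phi^\mu$ at $x^\mu$ can be computed with $y^\mu$ held fixed. Hence
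$$\Big\langle\nabla_x\Gamma(x^\mu,y^\mu)+\frac\mu2\nabla_x\|q_n(x^\mu,y^\mu)\|_2^2,\ x'-x^\mu\Big\rangle\le0\qquad\text{for all }x'.$$

Let $(\bar x,\bar y)$ be an accumulation point of $(x^\mu,y^\mu)$ as $\mu\to0$. The regularizer's gradient is bounded at fixed $\lambda$, so the following hold in the limit:

- $\langle\nabla_x\Gamma(\bar x,\bar y),x'-\bar x\rangle\le0$ for all $x'$;
- $\bar y$ minimizes $\Gamma(\bar x,\cdot)$;
- $\Gamma(\bar x,\bar y)=\max_x\min_y\Gamma(x,y)$.

By the first two properties and Lemma 2.2, $(\bar x,\bar y)$ is a $\lambda$-equilibrium. Let $v$ be its team payoff. Applying (3) to the adversary gives $v\le v_\lambda^*$.

Now take a stationary team profile that attains the minimum in $\mathcal M_nm_{n,\lambda}$ at every state. It guarantees $v^*_\lambda$ against every $y$. By the third property, the average of $v$ over states is therefore at least that of $v^*_\lambda$. Together with $v\le v^*_\lambda$, this gives $v=v^*_\lambda$. ∎

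### C.2 The Constant Payoff Property

*Proof of Corollary 4.5.* By Fact 2.3, there is a semialgebraic selection that maximizes $\|e\|$ over the $\lambda$-equilibria. Theorem 4.2, applied to this selection, shows that $\|e\|\to0$ uniformly over all $\lambda$-equilibria.

Iterating (1) shows that the vector in the statement equals $(1-\lambda)^l(v-P^lv)$. Equation (1) also gives $v-Pv=\frac\lambda{1-\lambda}(g-v)$. The bound (7) holds for every stationary profile, so
$$(1-\lambda)^l\,\|v-P^lv\|\le\exp(-\lambda l)\,\frac{2+\lambda l}{1-\lambda}\,\|e\|\le\frac{2\|e\|}{1-\lambda}.$$
The right-hand side does not depend on $l$, and it tends to zero uniformly over $\lambda$-equilibria. ∎
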